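\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{{\rm tw}}
\newcommand{\one}{\mathbf 1_{t>0}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}{\operatorname{av}}

\title{Weak KPZ Universality in the Critical Dimension\\ for Stochastically Forced Planar Fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study spectrally stable planar fronts of reaction-diffusion systems in three space dimensions, forced by noise of strength $\sigma$ that varies in time and in the transverse variables. At time $\exp(s/\sigma^2)$, with $s>0$ fixed and sufficiently small, we couple the position of the front to the solution of the two-dimensional KPZ equation. This identifies its one-point law and its Edwards--Wilkinson limit, both of which feel the nonlinearity at leading order. The same holds for a general class of analytic growth laws, which need not have a Cole--Hopf transform, a known invariant measure or a comparison principle. The proof freezes the front by phase tracking and then repeats the freezing on order $\sigma^{-2}$ successive scales.
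\end{abstract}

\section{Introduction}\label{sec:intro}
This paper concerns the large-scale roughness of planar fronts in reaction-diffusion systems of the form
\begin{equation}\label{eq:u}
\partial_tu=\Delta u+f(u)+\sigma g(u)\xi(t,y),\qquad u(0,x,y)=\Phi_0(x).
\end{equation}
Here $u\in\R^n$, the front $\Phi_0$ travels with speed $c_0$ along $x\in\R$, and $y$ ranges over a very large two-dimensional torus. The Gaussian field $\xi$ is smooth and has correlations of finite range. It represents a fluctuating control parameter, such as the intensity of light shone along the $x$-axis. A basic example is the Nagumo equation with a noisy threshold,
\begin{equation}\label{eq:nagumo}
\partial_tu=\Delta u+u(1-u)(u-a+\sigma\xi),\qquad 0<a<\tfrac12 .
\end{equation}

\paragraph{Phase tracking}
Van den Bosch and Hupkes \cite{BH24}, building on \cite{HH}, freeze a noisy planar wave on a cylinder by requiring the perturbation to be orthogonal to the adjoint neutral mode. The perturbation then decays, and its equation does not involve the position of the wave. Gaussian tail bounds keep it small for times of order $\exp(c/\sigma^2)$. Their cylinder has a fixed cross-section, so the wave cannot become rough. The sequel \cite{BH25} uses a $y$-dependent phase, as in the deterministic theory \cite{Kap,dRvW}. It treats transversally localised noise and reaches polynomial times in three dimensions.

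\paragraph{Weak universality}
Formal reductions \cite{KPZ,RRC} predict that the local phase of a front obeys the KPZ equation
\begin{equation}\label{eq:kpz:intro}
\partial_th=\Delta_yh+\beta|\nabla_yh|^2+\text{noise}.
\end{equation}
The weak universality problem asks for a proof that, for small noise, a general growth law has the same large-scale statistics as \eqref{eq:kpz:intro}. For one-dimensional interfaces there is an extensive theory; see \cite{HQ,HX} and, for recent references, \cite{Yang}. It relies on the subcriticality of \eqref{eq:kpz:intro}, which makes the relevant time scale a power of the small parameter.

For two-dimensional interfaces the equation is critical. Each dyadic scale contributes a relative correction of order $\sigma^2$, so the nonlinearity appears only at times $\exp(s/\sigma^2)$. For \eqref{eq:kpz:intro} itself this regime is understood through the work of Caravenna, Sun and Zygouras \cite{CSZ17,CSZ20}, Chatterjee and Dunlap \cite{CD} and Gu \cite{Gu}. These papers start from the Cole--Hopf transform, which needs an exactly quadratic nonlinearity. The anisotropic equation has been treated by means of its Gaussian invariant measure \cite{CET}. To our knowledge, it has been open for every $s>0$ whether the limits in \cite{CSZ17,CSZ20} hold for growth laws that are only approximately quadratic. One obstacle is that no power of $\sigma$ in the growth rate is negligible over such a time.

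\paragraph{Main result}
The time scale on which freezing works in \cite{BH24} has the same form as the time scale of the critical KPZ equation. We use this to prove weak universality for all $s$ in an interval $(0,s_0]$. Below, $\gamma(t,y)$ is the position of the front and $\kappa$ is the linear response of its speed to the fluctuating parameter.

\begin{theorem}[Interpretation of Theorem \ref{thm:main}]
Suppose that the front is spectrally stable, that $f$ and $g$ are analytic, and that $c_0\kappa\neq0$. Put $s_*=32\pi/(c_0\kappa)^2$. There is $s_0\in(0,s_*)$ such that for $0<s\le s_0$ and $T=\exp(s/\sigma^2)$, with suitable constants $m_\sigma$,
\[
\gamma(T,0)-m_\sigma\ \Longrightarrow\ \mathcal N\Big(0,\ \frac4{c_0^2}\log\frac1{1-s/s_*}\Big)\qquad\text{as }\sigma\to0 .
\]
Moreover, $\sigma^{-1}[\gamma(T,\sqrt T\,\cdot)-m_\sigma]$ converges, against test functions, to the solution at time one of the additive stochastic heat equation with noise strength $|\kappa|(1-s/s_*)^{-1/2}$.
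\end{theorem}

For \eqref{eq:nagumo} one has $c_0=(1-2a)/\sqrt2$ and $\kappa=\sqrt2$, so $s_*=32\pi/(1-2a)^2$. The result follows from a pathwise coupling to the KPZ equation, Theorem \ref{thm:coupling}. That theorem also covers local laws of the kind studied in \cite{HQ}, for instance
\[
\partial_th=\Delta_yh+(1+\sigma\xi)\sqrt{1+|\nabla_yh|^2}-1 .
\]
We do not reach the whole subcritical window $s<s_*$. As in \cite{BH24}, the constant in the exponent has to be small enough to exclude large local excursions. We also assume equal diffusion coefficients and noise that is constant along $x$.

\paragraph{Freezing on every scale}
Freezing expresses the shape of the front as an exponentially local functional of the slope of the phase and the noise. We then treat the phase in the same way: its small-scale part is a local functional of the slope of its large-scale part and the noise. This produces an effective equation on each scale. Three of its coefficients fail to contract, namely the viscosity, the quadratic coefficient and the response to the noise. We show that their averages move by only $\mathcal O(\sigma^2)$ per scale. The argument of \cite{BH24}, Gaussian tails against exponentially many unit boxes, then applies on each of the $\mathcal O(\sigma^{-2})$ scales. We never compute the flow of the coefficients. Instead, we compare the given law with the KPZ equation by the Schwarz lemma.

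Effective equations of this type come from the renormalisation group approach of Kupiainen \cite{Kup} and Duch \cite{Duch} to subcritical SPDEs. Related multiscale arguments above the critical dimension appear in \cite{BK,MU}. Fixing expectations by counterterms and symmetry, while bounding fluctuations through Cameron--Martin derivatives, is the strategy of \cite{LOTT}. What we add is an induction that closes in the critical dimension, where the Cameron--Martin norm is scale invariant.

\paragraph{Organisation}
In \S\ref{sec:main} we state the assumptions and results. The phase equation is derived in \S\ref{sec:phase}. We analyse one change of scale deterministically in \S\ref{sec:det} and probabilistically in \S\ref{sec:prob}. The iteration is carried out in \S\ref{sec:iter}.

\section{Main results}\label{sec:main}
We write $z=(t,y)\in\R^3$, $\nabla=\nabla_y$ and $\mathcal H=\partial_t-\Delta_y$. Balls $B(z,R)$ are Euclidean, and $\mathcal C^\alpha$ denotes a parabolic H\"older space. Each of our function spaces has local norms $\|X\|_z$, taken over $B(z,1)$. For a small rate $\mu>0$ we put
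\[
\|X\|=\sup_z\|X\|_z,\qquad N_z(X)=\sup_{z_1}e^{-\mu|z-z_1|}\|X\|_{z_1},
\]
and we define $N^*_z$ in the same way with $\mu/3$. Note that $N_{z_1}\le e^{\mu|z-z_1|}N_z$. Product spaces carry the maximum norm. The \emph{symmetries} are the translations of $z$ and the reflection $y\mapsto-y$, under which slopes $p$ also change sign.

\subsection{Deterministic setup}
\begin{itemize}
\item[(HTw)] The non-constant profile $\Phi_0$ solves $\Phi_0''+c_0\Phi_0'+f(\Phi_0)=0$ and converges exponentially fast as $x\to\pm\infty$.
\item[(Hf)] The maps $f,g:\R^n\to\R^n$ are locally Lipschitz, and real analytic near the closure of the range of $\Phi_0$.
\item[(HS)] On the bounded uniformly continuous functions, $\mathcal L_\tw=\partial_x^2+c_0\partial_x+Df(\Phi_0)$ has an algebraically simple eigenvalue at zero. Its remaining spectrum has real part at most $-2\varpi<0$.
\end{itemize}
By standard theory \cite{San}, there is an exponentially decaying adjoint eigenfunction $\psi_\tw$ with $\langle\Phi_0',\psi_\tw\rangle=1$, where the bracket denotes integration in $x$. Furthermore,
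\begin{equation}\label{eq:gap}
\|e^{t\mathcal L_\tw}v\|_\infty\le Ke^{-\varpi t}\|v\|_\infty\qquad\text{if }\langle v,\psi_\tw\rangle=0 .
\end{equation}
The \emph{phase} of a solution of \eqref{eq:u} is the continuous function $\gamma$ with $\gamma(0,\cdot)=0$ and
\[
\big\langle u(t,\cdot+\gamma(t,y),y)-\Phi_0,\psi_\tw\big\rangle=0 .
\]
It is unique as long as the derivative of the left-hand side in $\gamma$ does not vanish.

\subsection{Stochastic setup}
Fix $s>0$ and put $T=\exp(s/\sigma^2)$. The transverse torus is $\mathbb T^2=(\R/T\mathbb Z)^2$, whose side is much longer than the diffusive length $\sqrt T$. Let $\omega$ be white noise on $\mathbb M=(\R/T^2\mathbb Z)\times\mathbb T^2$, viewed as a periodic distribution on $\R^3$. The periodicity in time has no effect up to time $T$. We realise $\omega$ as the time derivative of a continuous $H^{-2}(\mathbb T^2)$-valued path, so that $\one\omega$ is always defined.
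\begin{itemize}
\item[(Hq)] We have $\xi=\rho*(\one\omega)$, where $\rho\in C_c^\infty(\R^3)$ is a probability density that is even in $y$ and supported in $\{t\ge0\}$.
\end{itemize}
Put $\bar\rho(y)=\int\rho(t,y)\,dt$; convolution with $\bar\rho$ acts on $y$ only. For $\beta,\kappa\in\R$, our reference process is the solution of
\begin{equation}\label{eq:kpz}
\mathcal Hh_{\rm KPZ}=\beta|\nabla h_{\rm KPZ}|^2+\sigma\kappa\,\bar\rho*\omega,\qquad h_{\rm KPZ}(0,\cdot)=0 .
\end{equation}

\subsection{Overview}
\paragraph{Step 1: A closed equation for the phase}
We consider growth laws
\begin{equation}\label{eq:h}
\mathcal Hh=\one\,\mathcal F(\nabla h,\sigma\xi),\qquad h=0\ \text{ for }t\le0,
\end{equation}
under the following condition.
\begin{itemize}
\item[(HF)] The map $\mathcal F$ is holomorphic from a ball about zero in $\mathcal C^{1/2}(\R^3;\mathbb C^2\times\mathbb C)$ into $C_b(\R^3)$. It is real on real arguments, commutes with the symmetries, and satisfies $|D\mathcal F(X)\dot X|(z)\le KN_z(\dot X)$ for some $K,\mu>0$. In addition, for constant slopes $w$,
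\[
\mathcal F(0)=0,\qquad D\mathcal F(0)(p,\zeta)=\kappa\zeta,\qquad \m{}\mathcal F(w,0)=\beta\,w\cdot w+\mathcal O(|w|^3).
\]
\end{itemize}
Any real analytic function of $(p(z),\zeta(z))$ that is even in $p$ and has this expansion is an example. A \emph{solution up to time $T$} is a real continuous $h$ on $\R\times\mathbb T^2$ such that $(\nabla h,\sigma\xi)$ lies in the domain of $\mathcal F$ and \eqref{eq:h} holds in distributions on $\{t<T\}$.

\begin{proposition}[see \S\ref{sec:phase}]\label{prop:phase}
Assume \textnormal{(HTw)}, \textnormal{(Hf)}, \textnormal{(HS)} and \textnormal{(Hq)}. There is a map $\mathcal F$ that satisfies \textnormal{(HF)} with
\begin{equation}\label{eq:coeff}
\beta=c_0/2,\qquad\kappa=-\langle g(\Phi_0),\psi_\tw\rangle
\end{equation}
and has the following property. If $h$ solves \eqref{eq:h} up to time $T$, then \eqref{eq:u} has a unique bounded classical solution on $[0,T]$, its phase is $\gamma=c_0t+h$, and
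\[
\sup_x|u(t,x+\gamma(t,y),y)-\Phi_0(x)|\le KN_{(t,y)}(\nabla h,\sigma\xi).
\]
\end{proposition}

\paragraph{Step 2: Coupling to the KPZ equation}
The core of the paper is the following statement.

\begin{theorem}[see \S\ref{sec:iter}]\label{thm:coupling}
Assume \textnormal{(HF)} and \textnormal{(Hq)}. There are $s_0,c>0$ such that for each $s\in(0,s_0]$ and all sufficiently small $\sigma$, equation \eqref{eq:h} has a solution $h$ up to time $T$ on an event $\Omega_\sigma$ of probability at least $1-e^{-c/\sigma^2}$. There is a constant $m$, depending on $\sigma$, such that $Y=h(T,\cdot)-h_{\rm KPZ}(T,\cdot)-m$ satisfies
\[
\E\big[\mathbf 1_{\Omega_\sigma}Y(0)^2\big]\le K\sigma^{1/4},\qquad
\E\Big[\mathbf 1_{\Omega_\sigma}\Big(\frac1\sigma\int Y(\sqrt Ty)\phi(y)\,dy\Big)^2\Big]\le K_\phi\,\sigma^{1/4}
\]
for each $\phi\in C_c(\R^2)$. Moreover, $N_{(T,0)}(\nabla h,\sigma\xi)\to0$ in probability.
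\end{theorem}

\paragraph{Step 3: Limit laws}
We quote the known limits for the reference process. For $\beta\kappa\ne0$ and $s<s_*$ we write
\[
s_*=\frac{8\pi}{(\beta\kappa)^2},\qquad
\Sigma_0=\frac1{\beta^2}\log\frac1{1-s/s_*},\qquad
\Sigma_\phi=\frac{\kappa^2}{1-s/s_*}\int_0^1\|e^{t\Delta_y}\phi\|_{L^2(\R^2)}^2\,dt .
\]

\begin{proposition}[{\cite[Thm.~2.15]{CSZ17}, \cite[Thm.~1.1]{CSZ20}}]\label{prop:csz}
Let $\tilde h$ solve \eqref{eq:kpz} on $\R^2$, with white noise on $\R^3$. Let $0<s<s_*$ and $\phi\in C_c(\R^2)$, and put $\tilde Y=\tilde h(T,\cdot)-\E\tilde h(T,0)$. Then, as $\sigma\to0$,
\[
\tilde Y(0)\Longrightarrow\mathcal N(0,\Sigma_0),\qquad
\frac1\sigma\int\tilde Y(\sqrt Ty)\phi(y)\,dy\Longrightarrow\mathcal N(0,\Sigma_\phi).
\]
\end{proposition}
In the notation of those papers, the solution is $\beta\tilde h(Tt/2,\sqrt Ty)$, the mollification scale is $T^{-1/2}$, and $\hat\beta^2=s/s_*$. Centring the first limit by the expectation uses the uniform moment bounds on the logarithm from \cite{CSZ20}.

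\begin{theorem}\label{thm:main}
Assume \textnormal{(HTw)}, \textnormal{(Hf)}, \textnormal{(HS)} and \textnormal{(Hq)}, and suppose that the constants \eqref{eq:coeff} are non-zero. There are $s_0\in(0,s_*)$ and $c>0$ such that the following holds for each $s\in(0,s_0]$. For small $\sigma$, the solution of \eqref{eq:u} and its phase exist on $[0,T]$ with probability at least $1-e^{-c/\sigma^2}$. As $\sigma\to0$, we have $\|u(T,\cdot+\gamma(T,0),0)-\Phi_0\|_\infty\to0$ in probability, and there are constants $m_\sigma$ with
\begin{equation}\label{eq:limits}
\gamma(T,0)-m_\sigma\Longrightarrow\mathcal N(0,\Sigma_0),\qquad
\frac1\sigma\int\big[\gamma(T,\sqrt Ty)-m_\sigma\big]\phi(y)\,dy\Longrightarrow\mathcal N(0,\Sigma_\phi)
\end{equation}
for all $\phi\in C_c(\R^2)$. The limits \eqref{eq:limits} also hold, with $h$ in place of $\gamma$, for every growth law in Theorem \ref{thm:coupling} with $\beta\kappa\neq0$.
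\end{theorem}
\begin{proof}
By the three results above, it suffices to compare $h_{\rm KPZ}$ with $\tilde h$. Couple their noises to agree on $[0,T]\times(-T/2,T/2)^2$. By the Feynman--Kac formula, $Z=e^{\beta h_{\rm KPZ}(T,y)}$ and $\tilde Z=e^{\beta\tilde h(T,y)}$ are averages, over Brownian paths from $y$, of exponentials of centred Gaussians with variance at most $K\sigma^2T$. For $|y|\le T/8$ the exponents agree outside a set of paths of measure $Ke^{-cT}$. The inequalities of Minkowski and Jensen give
\[
\|Z-\tilde Z\|_{L^2}\le Ke^{K\sigma^2T-cT},\qquad\|Z^{-1}\|_{L^2}+\|\tilde Z^{-1}\|_{L^2}\le2e^{K\sigma^2T}.
\]
Hence $\E|h_{\rm KPZ}(T,y)-\tilde h(T,y)|\le Ke^{-cT/2}$, which is negligible in both limits.
\end{proof}

\section{Evolution equation of the phase}\label{sec:phase}
In this section we freeze the front separately above each point $y$. Substitute
\[
u(t,x,y)=U(t,x-c_0t-h(t,y),y),\qquad U=\Phi_0+v,
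\]
and write $p=\nabla h$ and $\zeta=\sigma\xi$. The chain rule turns \eqref{eq:u} into
\begin{equation}\label{eq:v}
(\mathcal H-\mathcal L_\tw)v=(\mathcal Hh)\,\partial_xU+\mathcal N,
\end{equation}
where
\[
\mathcal N=(p\cdot p)\,\partial_x^2U-2p\cdot\nabla\partial_xv+f(U)-f(\Phi_0)-Df(\Phi_0)v+\zeta g(U).
\]
The right-hand side of \eqref{eq:v} is orthogonal to $\psi_\tw$ precisely when $\mathcal Hh$ equals
\[
\mathcal P(v,p,\zeta)=-\langle\mathcal N,\psi_\tw\rangle\big/\langle\partial_xU,\psi_\tw\rangle .
\]
For functions that also depend on $x$, local norms are taken over $B(z,1)\times\R$.

\begin{proof}[Proof of Proposition \ref{prop:phase}]
For $r\in\mathcal C^{1/2}$ with $\langle r,\psi_\tw\rangle\equiv0$, put
\[
\mathcal Tr(t)=\int_0^\infty e^{\tau\Delta_y}e^{\tau\mathcal L_\tw}r(t-\tau)\,d\tau .
\]
If $\mu$ is small compared with $\varpi$, then \eqref{eq:gap} gives $\sup_x|\mathcal Tr|(z)\le KN_z(r)$. Interior Schauder estimates give the same bound for the local $\mathcal C^{5/2}$-norm.

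Regard $(p,\zeta)$ as given and consider the equation
\[
v=\mathcal T\big(\mathcal N+\mathcal P\,\partial_xU\big).
\]
By (Hf), the bracket is a holomorphic $\mathcal C^{1/2}$-valued function of $(v,p,\zeta)$ near zero in $\mathcal C^{5/2}\times\mathcal C^{1/2}\times\mathcal C^{1/2}$. It is local in $z$. It vanishes at the origin, as do its derivatives in $v$ and $p$. The right-hand side is therefore a contraction on a small ball, both in $\|\cdot\|$ and in each $N_z$. The fixed point $v(p,\zeta)$ is holomorphic, is Lipschitz in each $N_z$, is orthogonal to $\psi_\tw$, and satisfies $\|v\|\le K(\|p\|^2+\|\zeta\|)$.

Put $\mathcal F(p,\zeta)=\mathcal P(v(p,\zeta),p,\zeta)$. It commutes with the symmetries by uniqueness of the fixed point. Thus (HF) holds with the stated $\kappa$ and with $\beta=-\langle\Phi_0'',\psi_\tw\rangle$. Pairing the identity $\mathcal L_\tw(x\Phi_0')=2\Phi_0''+c_0\Phi_0'$ with $\psi_\tw$ gives $\beta=c_0/2$.

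Now let $h$ solve \eqref{eq:h}. Since $p$ and $\zeta$ vanish for $t\le0$, so do all Picard iterates for $v$, and hence so do $v$ and $\mathcal F$. As $\mathcal F(p,\zeta)\in\mathcal C^{1/2}$, the function $h$ is a classical solution, and \eqref{eq:v} holds. This yields a bounded classical solution of \eqref{eq:u}, which is unique by Gronwall's inequality. The final bound is the Lipschitz estimate for $v$.
\end{proof}

\section{Effective forces and the change of scale}\label{sec:det}
In this section we define the passage from one scale to the next. We show that it contracts when finitely many coefficient fields are small.

Constants $C$ depend only on $\mu$, $\mathcal F$ and the fixed kernels. Constants $C_\Lambda$ may also depend on a large scale factor $\Lambda$. We take $\delta>0$ so small that every product $C_\Lambda\delta$ below is at most $\Lambda^{-3}$. By the Schwarz lemma we mean the bound $\|Y(X)-Y(0)\|\le2M\|X\|$, valid for holomorphic maps that are bounded by $M$ on a unit ball.

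\subsection{Basic properties}
Let $\mathcal B$ be the open unit ball of pairs $X=(p,\eta)$, where $p:\R^3\to\mathbb C^2$ has local norms $C^2$ and $\eta:\R^3\to\mathbb C$ has local norms $L^2$. The variable $\eta$ will be a shift of the noise. Write $|F|_z=\max_{|\alpha|\le6}|\partial^\alpha F(z)|$.

A \emph{force} is a holomorphic map $V:\mathcal B\to C_b^6(\R^3)$. Its norm $\tn V$ is the least $M$ for which
\begin{equation}\label{eq:norm}
|V(X)|_z\le M,\qquad|DV(X)\dot X|_z\le MN_z(\dot X)
\end{equation}
hold for all $X\in\mathcal B$, $\dot X$ and $z$. By continuity, $DV(X)$ extends to directions of polynomial growth.

To accommodate the initial time we use \emph{pairs} $\mathbf V=(V,V^+)$ of forces in which $V^+(X)$ vanishes for $t\le0$. The norm $\tn{\mathbf V}$ is the least $M\ge\max(\tn V,\tn{V^+})$ for which
\[
|V^+(X)-V(X)|_z\le Me^{-\mu t},\qquad t\ge0,\ X\in\mathcal B.
\]

\begin{lemma}\label{lem:bilinear}
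If $\|X\|\le3/4$, then $|D^2V(X)[X_1,X_2]|_z\le C\tn V\,N^*_z(X_1)N_z^*(X_2)$.
\end{lemma}
\begin{proof}
Cauchy's estimate and \eqref{eq:norm} give the bound $C\tn VN_z(X_1)\|X_2\|$, and likewise with the indices exchanged. For directions of norm one supported near $z_1$ and $z_2$, the geometric mean of these bounds is $C\tn Ve^{-\mu(|z-z_1|+|z-z_2|)/2}$. Now sum over a partition of unity.
\end{proof}

Let $G$ be the fundamental solution of $\mathcal H$. Choose $\chi\in C_c^\infty(B(0,1))$, even in $y$ and equal to one near zero, and put $\Gamma_1=\chi G$. Then $\mathcal H(\Gamma_1*F)=F-k_1*F$, where $k_1$ is smooth, is supported in $B(0,1)\cap\{t\ge0\}$, and has integral one. With $S(t,y)=(\Lambda^2t,\Lambda y)$, the kernels $\Gamma=\Lambda^{-2}\Gamma_1\circ S^{-1}$ and $k=\Lambda^{-4}k_1\circ S^{-1}$ satisfy
\begin{equation}\label{eq:split}
\mathcal H(\Gamma*F)=F-k*F .
\end{equation}
The kernel $\nabla\Gamma$ is integrable, and convolution with it annihilates functions of $t$ alone.

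\begin{lemma}\label{lem:fixed}
Let $\tn V\le\delta$. For $(p,\eta)\in\mathcal B$ with $\|p\|\le1/2$, the equation
\begin{equation}\label{eq:F}
F=V(p+\nabla\Gamma*F,\eta)
\end{equation}
has a unique solution with $\|F\|_{C^6}\le\delta$. It depends holomorphically on $(p,\eta)$ and $V$, and $|DF\,\dot X|_z\le2\delta N_z(\dot X)$. For a pair of norm at most $\delta$, the two solutions satisfy $|F^+-F|_z\le4\delta e^{-\mu t}$.
\end{lemma}
\begin{proof}
We have $N_z(\nabla\Gamma*F)\le C_\Lambda\sup_{z_1}e^{-\mu|z-z_1|}|F|_{z_1}$. So the right-hand side of \eqref{eq:F} contracts by a factor $C_\Lambda\delta$, both uniformly and in each of these weighted norms. All the stated properties are preserved by Picard iteration from $F=0$.
\end{proof}

Define the dilation of $X=(p,\eta)$ and the averaging operator by
\[
\hat X=(\hat p,\hat\eta)=(\Lambda^{-1}p\circ S^{-1},\ \Lambda^{-2}\eta\circ S^{-1}),\qquad\mathcal AF=\Lambda^2(k*F)\circ S .
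\]
The force on the next scale is
\[
(\mathcal RV)(X)=\mathcal AF(\hat X),
\]
and $\mathcal R$ acts on pairs componentwise. Since $S$ has determinant $\Lambda^4$, the dilation of $\eta$ preserves $L^2$-norms. This is where the critical dimension enters. In particular,
\begin{equation}\label{eq:dil}
\|\hat p\|_z\le\Lambda^{-1}\|p\|_{S^{-1}z},\qquad\|\hat\eta\|_z\le\|\eta\|_{S^{-1}z},
\end{equation}
and the same inequalities hold for $N_z$. Hence $\tn{\mathcal RV}\le C_\Lambda\delta$ whenever $\tn V\le\delta$.

\subsection{Contraction}
Let $e_1,e_2$ be the constant unit slopes. We attach the following fields to a force:
\[
\mathsf a_i(z)=D_pV(0)[e_i](z),\qquad
\mathsf b_{il}(z)=D_pV(0)[(y'_l-y_l)e_i](z),\qquad
\mathsf c_{il}(z)=D_p^2V(0)[e_i,e_l](z).
\]
Here $y'$ is the spatial variable of the direction. We also define the response to the noise, $\mathsf q$, by
\[
\int_{\R^3}D_\eta V(0)[\eta]\,dz=\int_{\R^3}\mathsf q\,\eta\,dz\qquad\text{for compactly supported }\eta\in L^2 .
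\]
By \eqref{eq:norm}, the fields $V(0),\mathsf a,\mathsf b,\mathsf c$, their Lipschitz constants in $z$, and the local $L^2$-norms $\|\mathsf q\|_z$ are bounded by $C\tn V$.

\begin{proposition}\label{prop:contract}
Let $\Lambda$ be sufficiently large. Suppose that $\tn V\le\delta$ and
\begin{equation}\label{eq:small}
|V(0)(z)|,\ |\mathsf a(z)|,\ |\mathsf b(z)|,\ |\mathsf c(z)|,\ \|\mathsf q\|_z\ \le\ \delta\Lambda^{-3}\qquad\text{for all }z .
\end{equation}
Then $\tn{\mathcal RV}\le\delta\Lambda^{-1/2}$. If also $\tn{\mathbf V}\le\delta$ and $\|V^+(0)\|_\infty\le\delta\Lambda^{-3}$, then $\tn{\mathcal R\mathbf V}\le\delta\Lambda^{-1/2}$.
\end{proposition}

We call $Q=SB(z',1)$ a \emph{cell}; its volume is $C\Lambda^4$. Derivatives of $\mathcal AE$ fall on $k$, so
\begin{equation}\label{eq:A}
|\mathcal AE|_{z'}\le C\Lambda^{-2}\int_Q|E|\,dz .
\end{equation}
In the next two lemmas, $(p,\eta)$ and $(p_1,\eta_1)$ are dilations of elements of $\mathcal B$. Thus $\|p\|,\|p_1\|\le\Lambda^{-1}$, while $\eta$ and $\eta_1$ have $L^2$-norm at most one on each cell. We have $N_z^*(\eta)^2\le C\int e^{-2\mu|z-z_1|/3}|\eta(z_1)|^2dz_1$, and therefore
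\begin{equation}\label{eq:cell}
\int_AN_z^*(\eta)\,dz\le C|A|^{1/2}\qquad\text{for every subset $A$ of a cell.}
\end{equation}
We say that $E$ is \emph{negligible} if $\|\mathcal AE\|_{C^6}\le C\delta\Lambda^{-1}\log\Lambda$. By \eqref{eq:A} and \eqref{eq:cell}, functions bounded by $C\delta\Lambda^{-3}$ or by $C\delta\Lambda^{-1}N_z(\eta)$ are negligible. Finally, put $R=1+3\mu^{-1}\log\Lambda$. Then $N_z(X)\le\Lambda^{-3}\|X\|$ whenever $X$ vanishes on $B(z,R)$.

\begin{lemma}\label{lem:reduce}
If $\tn V\le\delta$, then $DF(p,\eta)(p_1,\eta_1)-\mathcal M_V$ is negligible, where
\[
\mathcal M_V=D_pV(0)p_1+D_p^2V(0)[p,p_1]+D_\eta V(0)\eta_1 .
\]
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:F} and using Cauchy's estimate in the slope gives
\[
DF(p,\eta)(p_1,\eta_1)=DV(p,\eta)(p_1,\eta_1)+\mathcal O(C_\Lambda\delta^2).
\]
We have $|V(\cdot,\eta)-V(\cdot,0)|(z)\le\delta N_z(\eta)$ on the whole unit ball of slopes. Further Cauchy estimates in the slope therefore give
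\begin{align*}
D_pV(p,\eta)p_1&=D_pV(0)p_1+D_p^2V(0)[p,p_1]+\mathcal O\big(\delta\Lambda^{-3}+\delta\Lambda^{-1}N_z(\eta)\big),\\
D_\eta V(p,\eta)\eta_1&=D_\eta V(0,\eta)\eta_1+\mathcal O\big(\delta\Lambda^{-1}N_z(\eta_1)\big).
\end{align*}

It remains to treat $E=[D_\eta V(0,\eta)-D_\eta V(0,0)]\eta_1$. Fix $z$. Let $\eta^z$ be the restriction of $\eta$ to $B(z,R+2)$, and let $\eta_1^z$ be the restriction of $\eta_1$ to $B(z,R)$. Their $L^2$-norms $\nu(z)$ and $\nu_1(z)$ are at most one. We claim that
\begin{equation}\label{eq:E}
|E(z)|\le C\delta\big(\nu(z)\nu_1(z)+\Lambda^{-3}\big).
\end{equation}
Replacing $\eta_1$ by $\eta_1^z$ costs at most $2\delta\Lambda^{-3}$. If $\nu(z)\ge1/2$, the claim now follows from \eqref{eq:norm}. Otherwise, for complex $|\theta|\le1/2$, both $\eta+\theta\eta_1^z$ and $\eta^z+\theta\eta_1^z$ lie in the unit ball. The corresponding values of $V$ at $z$ differ by at most $\delta\Lambda^{-3}$. By Cauchy's estimate in $\theta$, we may replace $\eta$ by $\eta^z$ at a cost of $2\delta\Lambda^{-3}$. The Schwarz lemma bounds what is left by $2\delta\nu(z)\nu_1(z)$.

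This proves \eqref{eq:E}. Since $\int_Q\nu\nu_1\le CR^3$, the function $E$ is negligible.
\end{proof}

\begin{lemma}\label{lem:mainterm}
Under the respective assumptions of Proposition \ref{prop:contract}, the functions $\mathcal M_V$ and $\mathcal M_{V^+}$ are negligible.
\end{lemma}
\begin{proof}
The first spatial derivatives of $p$ and $p_1$ are $\mathcal O(\Lambda^{-2})$. Their time derivatives and second derivatives are $\mathcal O(\Lambda^{-3})$. Taylor expansion at $z$, together with \eqref{eq:norm} and Lemma \ref{lem:bilinear}, gives
\begin{equation}\label{eq:slope}
\big|D_pV(0)p_1+D_p^2V(0)[p,p_1]\big|(z)\le C\big(\Lambda^{-1}|\mathsf a|+\Lambda^{-2}|\mathsf b|+\Lambda^{-2}|\mathsf c|+\delta\Lambda^{-3}\big)\le C\delta\Lambda^{-3}.
\end{equation}

Next, a derivative of $\mathcal AD_\eta V(0)\eta_1$ at $z'$ has the form $\Lambda^{-2}\int\varrho\,D_\eta V(0)\eta_1\,dz$. Here $\varrho$ is supported in $Q$, is bounded by $C$, and has Lipschitz constant $C/\Lambda$. By \eqref{eq:norm},
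\[
\big|D_\eta V(0)[(\varrho(z)-\varrho)\eta_1]\big|(z)\le C\delta\Lambda^{-1}e^{-\mu\operatorname{dist}(z,Q)/3}N_z^*(\eta_1).
\]
By \eqref{eq:cell}, the integral of this over $\R^3$ is at most $C\delta\Lambda$. We may therefore move $\varrho$ inside, which leaves
\[
\Lambda^{-2}\Big|\int\mathsf q\,\varrho\,\eta_1\Big|\le C\Lambda^{-2}\|\mathsf q\|_{L^2(Q)}\le C\delta\Lambda^{-3}.
\]
Thus $\mathcal M_V$ is negligible. Since \eqref{eq:slope} is a pointwise bound, so is
\[
\widetilde{\mathcal M}=\one\big(D_pV(0)p_1+D_p^2V(0)[p,p_1]\big)+D_\eta V(0)[\one\eta_1].
\]

For $t\ge R$ we have $|V^+-V|\le\delta\Lambda^{-3}$ on $\mathcal B$, while $V^+=0$ for $t\le0$. By Cauchy's estimate and \eqref{eq:norm}, this gives $|\mathcal M_{V^+}-\widetilde{\mathcal M}|\le C\delta\Lambda^{-3}$ for $|t|\ge R$. On the layer $|t|\le R$ the difference is at most $C\delta(\Lambda^{-1}+N_z(\eta_1))$. This layer meets a cell in a set of volume at most $CR\Lambda^2$. By \eqref{eq:A} and \eqref{eq:cell}, it contributes at most $C\delta R/\Lambda$.
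\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contract}]
Write $\delta'=\delta\Lambda^{-1}\log\Lambda$. The two lemmas show that
\[
\|D(\mathcal RV)(X)\dot X\|_{C^6}\le C\delta'\|\dot X\| .
\]
To insert the weight, suppose that $N_{z'}(\dot X)\le1$. A smooth cut-off splits $\dot X$ into a part of norm at most $C$ and a part that vanishes on $B(z',3)$. At any $z\in SB(z',1)$, the dilation of the second part has weighted norm at most
\[
C\sup_{d\ge2}e^{-\mu\Lambda(d-1)+\mu d}\le Ce^{-\mu\Lambda}.
\]
By Lemma \ref{lem:fixed} and \eqref{eq:A}, it contributes at most $C\delta\Lambda^2e^{-\mu\Lambda}$. Furthermore, $F(0)=V(0)+\mathcal O(C_\Lambda\delta^2)$ is negligible. Hence $\tn{\mathcal RV}\le C\delta'$, and the same argument applies to $V^+$.

The force $\mathcal RV^+$ vanishes for $t'\le0$, because $k$ is supported in $\{t\ge0\}$. For $0\le t'\le2$, the bounds above give $|\mathcal RV^+-\mathcal RV|_{z'}\le C\delta'e^{-\mu t'}$. For $t'\ge2$, Lemma \ref{lem:fixed} gives the stronger bound $C\delta\Lambda^2e^{-\mu\Lambda^2(t'-1)}$. Finally, $C\delta'\le\delta\Lambda^{-1/2}$ for large $\Lambda$.
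\end{proof}

\section{Concentration and the marginal coefficients}\label{sec:prob}
In this section the force depends on a white noise $\omega$ on a torus $\mathbb M$ whose sides are at least two. We show that the averages of $\mathsf b$, $\mathsf c$ and $|\mathsf q|^2$ are almost unchanged by $\mathcal R$. No constant depends on $\mathbb M$. We write $\|\cdot\|_2$ for the norm of $L^2(\mathbb M)$, and $\av$ for the average over $\mathbb M$.

Let $0<\eps<1$, and let $\Omega'$ be an event of probability at least $1/2$. We denote conditioning on $\Omega'$ by $\mathbb P'$ and $\E'$. A random force on $\Omega'$ is \emph{consistent} if
\[
V(\omega+\eps^{-1}\eta_1;p,\eta)=V(\omega;p,\eta+\eta_1)
\]
for all real $\eta_1\in L^2(\mathbb M)$ for which both sides are defined. It is \emph{stationary} if, in addition, $\Omega'$ is invariant under the symmetries and $V$ commutes with their joint action on $(\omega,p,\eta)$. In that case reflection gives $\E'\mathsf a=0$. By uniqueness in Lemma \ref{lem:fixed}, both properties pass to $F$. They also pass to $\mathcal RV$, with respect to the white noise $\Lambda^2\omega\circ S$ on the rescaled torus.

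A Banach-valued random variable $Y$ on $\Omega'$ is \emph{$M$-regular} if $\|Y\|\le M$ and
\begin{equation}\label{eq:reg}
\|Y(\omega+\eps^{-1}\eta)-Y(\omega)\|\le M\|\eta\|_2
\end{equation}
whenever both points lie in $\Omega'$. Suppose that $Y$ extends consistently to a holomorphic function of $\eta$ that is bounded by $M$ for $\|\eta\|_2<1/2$. Then $Y$ is $4M$-regular, by the Schwarz lemma for small $\eta$ and by boundedness for large $\eta$. In particular, all coefficient fields of a consistent force are $C\tn V$-regular.

\begin{proposition}\label{prop:drift}
Let $V$ be stationary with $\tn V\le\delta$. Then
\begin{equation}\label{eq:drift}
|\E'\mathsf b(\mathcal RV)-\E'\mathsf b(V)|+|\E'\mathsf c(\mathcal RV)-\E'\mathsf c(V)|\le C_\Lambda\eps^2 .
\end{equation}
If the random field $\eta_1$ commutes with translations and is $1$-regular in the uniformly local $L^2$-norm, then
\begin{equation}\label{eq:drift:q}
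\big|\E'\av\big[\eta_1\,\big(\mathsf q(\mathcal RV)\circ S^{-1}-\mathsf q(V)\big)\big]\big|\le C_\Lambda\eps^2 .
\end{equation}
\end{proposition}

The square is essential, since we shall take order $\eps^{-2}$ steps. It comes from estimating a covariance of two quantities that each fluctuate by $\mathcal O(\eps)$.

\begin{lemma}\label{lem:conc}
Let $Y$ be a complex $M$-regular random variable. Suppose that for $\|\eta\|_2<1$ the bound \eqref{eq:reg} holds with a constant $M_1\le M$. Then, for $0<\tau<1$,
\[
\mathbb P'\big(|Y-\E'Y|>\tau M\big)\le Ce^{-c\tau^2/\eps^2},\qquad
\|Y-\E'Y\|_{L^2(\mathbb P')}\le C\big(M_1\eps+Me^{-c/\eps^2}\big).
\]
\end{lemma}
\begin{proof}
We may assume that $Y$ is real, with median $m$ under $\mathbb P'$. The set $\Omega'\cap\{Y\le m\}$ has probability at least $1/4$. Its Cameron--Martin neighbourhood of radius $\tau/\eps$ does not meet $\Omega'\cap\{Y>m+\tau M_1\}$. By the Gaussian isoperimetric inequality \cite{Bor}, the complement of this neighbourhood has probability at most $Ce^{-c\tau^2/\eps^2}$. The lower tail is treated in the same way. Integrating the tails and using $|Y|\le M$ bounds $\|Y-m\|_{L^2}$, and hence $|m-\E'Y|$. Both claims follow.
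\end{proof}

\begin{lemma}\label{lem:decouple}
Let $A$ be a bounded random holomorphic function on the ball of radius $1/4$ in $C_b^2(\R^3;\mathbb C^4)$. Suppose that $DA(P)\dot P$ is $MN_0^*(\dot P)$-regular for all deterministic $P$ and $\dot P$. Let $\Psi$ be $1$-regular in $C_b^6$, with $\E'\Psi=0$ and $\|\Psi\|_{C^2}\le1/8$. Then
\[
|\E'A(\Psi)-\E'A(0)|\le CM\eps^2 .
\]
\end{lemma}
\begin{proof}
Take a partition of unity $\sum_{\mathbf m\in\mathbb Z^3}\chi_{\mathbf m}^2=1$, formed by translates of a smooth function supported in $(-1,1)^3$. Expanding each $\chi_{\mathbf m}\Psi$ in a Fourier series and suppressing the vector index, we obtain
\[
\Psi=\sum_{\mathbf m,\mathbf n\in\mathbb Z^3}\Psi_{\mathbf{mn}}e_{\mathbf{mn}},\qquad e_{\mathbf{mn}}=\chi_{\mathbf m}e^{i\mathbf n\cdot z}.
\]
The coefficient $\Psi_{\mathbf{mn}}$ is centred and $C\langle\mathbf n\rangle^{-6}$-regular, where $\langle\mathbf n\rangle=(1+|\mathbf n|^2)^{1/2}$. Its $L^2(\mathbb P')$-norm is thus at most $C\eps\langle\mathbf n\rangle^{-6}$. The variable $DA(0)e_{\mathbf{mn}}$ is $CM\langle\mathbf n\rangle^2e^{-\mu|\mathbf m|/3}$-regular. Since $\E'DA(0)\Psi$ is the sum of the covariances of these variables, Lemma \ref{lem:conc} bounds it by $CM\eps^2$.

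As in Lemma \ref{lem:bilinear}, for $\|P\|\le1/8$ we have
\[
|D^2A(P)[e_{\mathbf{mn}},e_{\mathbf m'\mathbf n'}]|\le CM\langle\mathbf n\rangle^2\langle\mathbf n'\rangle^2e^{-\mu(|\mathbf m|+|\mathbf m'|)/6}.
\]
So the second-order Taylor remainder also has expectation at most $CM\eps^2$ in modulus.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Take a constant slope $|w|\le1/4$ and a direction $(p_1,\eta_1)$ of one of the following types:
\begin{itemize}
\item[(i)] $(e_i,0)$;
\item[(ii)] $(y_le_i,0)$, with $w=0$;
\item[(iii)] $(0,\eta_1)$ with $\eta_1$ as in the statement, and $w=0$.
\end{itemize}
Put $F_1=DF(w,0)(p_1,\eta_1)$. The mean of $F(w,0)$ is constant in $z$ by stationarity. The same holds for $F_1$ in cases (i) and (iii). In case (ii), $F_1$ is the sum of a stationary field and $y_lD_pF(0)e_i$, and the latter has mean zero by reflection. Consequently,
\[
\Psi=\nabla\Gamma*F(w,0)\qquad\text{and}\qquad\Psi_1=\langle z\rangle^{-1}\,\nabla\Gamma*F_1
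\]
have mean zero in all cases. By Lemma \ref{lem:fixed}, they are $C_\Lambda\delta$-regular in $C_b^6$.

Differentiating \eqref{eq:F} gives $F_1(0)=A(\Psi,\Psi_1)$, where
\[
A(P,P_1)=DV(w+P,0)\big[p_1+\langle z\rangle P_1,\ \eta_1\big](0).
\]
By \eqref{eq:norm} and Lemma \ref{lem:bilinear}, the derivative of $A$ is bounded by $C\delta N_0^*$. This remains true when the second argument of $V$ ranges over the ball of radius $1/2$. Since the dependence on the regular field $\eta_1$ is linear, Lemma \ref{lem:decouple} applies. It yields
\begin{equation}\label{eq:key}
\E'DF(w,0)[p_1,\eta_1](0)=\E'DV(w,0)[p_1,\eta_1](0)+\mathcal O(C_\Lambda\eps^2).
\end{equation}

In $\mathsf b(\mathcal RV)$ and $\mathsf c(\mathcal RV)$, the factor $\Lambda^2$ in $\mathcal A$ cancels against the dilation of the directions. Also $\int k=1$. So case (ii) gives the bound for $\mathsf b$. Case (i), followed by Cauchy's estimate in $w$, gives the bound for $\mathsf c$.

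Finally, write $\eta_1$ as the sum of its restrictions to the period cells of $\mathbb M$. The definition of $\mathsf q$ and a change of variables show that
\[
\av\big[D_\eta V(0)\eta_1\big]=\av\big[\eta_1\,\mathsf q(V)\big],\qquad
\av\big[D_\eta F(0)\eta_1\big]=\av\big[\eta_1\,\mathsf q(\mathcal RV)\circ S^{-1}\big].
\]
By stationarity, case (iii) of \eqref{eq:key} is therefore \eqref{eq:drift:q}.
\end{proof}

\section{Stability across scales}\label{sec:iter}
In this section we prove Theorem \ref{thm:coupling}. We treat two equations in parallel, with $\iota=0$ referring to \eqref{eq:kpz} and $\iota=1$ to \eqref{eq:h}. Heights are measured in units of a small constant $\lambda$, and we put
\[
\eps=\sigma/\lambda^2,\qquad J=\min\{j:\Lambda^{2j}\ge T\},\qquad r_j=\min(2^j,\eps^{-1/4}).
\]
The constants are chosen in the order $\Lambda,\delta,\lambda,s_0$. Note that $J\eps^2\le s\lambda^{-4}+\eps^2$.

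A \emph{random pair} on events $\Omega'\supset\Omega^+$ consists of a stationary force $V$ on $\Omega'$ and a consistent force $V^+$ on $\Omega^+$. We require that $\Omega^+$ is invariant under spatial translations and that $V^+$ commutes with them. To \emph{centre} the pair, we subtract from $V$ and $V^+$ the deterministic quantities
\[
m=\E'V(0),\qquad m^+(t)=\vartheta(t)m+\E\big[V^+(0)-\vartheta V(0)\,\big|\,\Omega^+\big](t).
\]
Here $\vartheta$ is a fixed smooth function of $t$ that equals zero for $t\le0$ and one for $t\ge1$. Centring is linear, and it increases a uniform bound on $\tn{\mathbf V}$ by at most a factor $C$. Afterwards $V(0)$ has conditional mean zero, and the conditional mean of $V^+(0)$ is at most $C(1-\mathbb P(\Omega^+))$ times that bound. Centring does not change the quantity
\[
\mathfrak m(V)=|\E'\mathsf b|+|\E'\mathsf c|+\E'\av|\mathsf q|^2 .
\]

\subsection{The first scale}
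In the new units, the two right-hand sides are
\[
\mathcal G^0(P)=\lambda\beta\,P\cdot P+\lambda\kappa\,\bar\rho*(\eps\omega+\eta),\qquad
\mathcal G^1(P)=\lambda^{-1}\mathcal F\big(\lambda P,\ \lambda^2\rho*(\eps\omega+\eta)\big).
\]
We obtain $\mathcal G^{\iota,+}$ by multiplying both $\eps\omega+\eta$ and the result by $\one$. For each of these four maps $\mathcal G$, we define a force $U$ by
\begin{equation}\label{eq:first}
U(p,\eta)=k_1*\mathcal G(P),\qquad P=p+\nabla\Gamma_1*\mathcal G(P).
\end{equation}

\begin{lemma}\label{lem:first}
For small $\lambda$ and $s$, equation \eqref{eq:first} defines random pairs $\mathbf U^0$ and $\mathbf U^1$ on events $\Omega_0\supset\Omega_0^+$, with
\[
\mathbb P(\Omega_0^+)\ge1-CT^4e^{-c/\eps^2},\qquad\tn{\mathbf U^\iota}\le C\lambda,\qquad\mathfrak m(U^1-U^0)\le C\eps .
\]
\end{lemma}
\begin{proof}
We control the noise through the Gaussian field
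\[
\Xi=\eps\big(\rho*\omega,\ \ \Gamma_1*\bar\rho*\omega,\ \ \nabla\Gamma_1*\bar\rho*\omega,\ \ k_1*\bar\rho*\omega\big).
\]
Its first three components are measured in $\mathcal C^{1/2}$ and the last in $C^6$. The kernels have compact support, are smooth in $y$, and are Lipschitz in $t$ apart from a jump at $t=0$. So they map local $L^2$ boundedly into these spaces, and $\eps^{-1}\|\Xi\|_z$ has Gaussian tails. Let $\Omega_0=\{\|\Xi\|\le1\}$. For $\Omega_0^+$, require the same bound also with $\one\omega$ in place of $\omega$. A union bound gives the stated probability.

Since $D_p\mathcal F(0)=0$, the Schwarz lemma and (HF) show that, on bounded sets and for small $\lambda$, the map $\mathcal G^1$ is bounded by $C\lambda$. Its derivative in $(P,\eta,\Xi)$ is bounded at $z$ by $C\lambda N_z$. The same holds for $\mathcal G^0$ after convolution with $\Gamma_1$, $\nabla\Gamma_1$ or $k_1$. Convolution with $\nabla\Gamma_1$ maps $L^\infty$ into $\mathcal C^{1/2}$. The proof of Lemma \ref{lem:fixed} therefore gives a solution $P\in\mathcal C^{1/2}$ that is holomorphic in $(p,\eta,\Xi)$ for $\|\Xi\|<2$, and Lipschitz in each $N_z$. The data for $U^{\iota,+}$ and $U^\iota$ agree for $t\ge C$, so that proof also gives $\tn{\mathbf U^\iota}\le C\lambda$.

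At $\Xi=0$ we have $D_pU^\iota(0)=0$, and a constant slope $p=w$ with $\eta=0$ gives $P=w$. Hence $\mathsf b=0$, $\mathsf c=2\lambda\beta I$ and $\mathsf q=\lambda\kappa$ for both values of $\iota$. Now apply Lemma \ref{lem:bilinear} and Cauchy's estimate, with $\Xi$ as an additional variable. They bound the coefficients $|\mathsf b(0)|$, $|\mathsf c(0)|$ and $\|\mathsf q\|_0$ of $U^1-U^0$ by
\[
C\int e^{-\mu|z|/3}N_z^*(\Xi)\,dz .
\]
The second moment of this quantity is at most $C\eps^2$.
\end{proof}

\subsection{Induction over scales}
\begin{proposition}\label{prop:iterate}
There are $\Lambda,\delta,\lambda,s_0,c>0$ such that the following holds for $s\le s_0$ and small $\sigma$. For $0\le j\le J$ there are random pairs $\mathbf V_j^0$ and $\mathbf V_j^1$ on decreasing events $\Omega_j\supset\Omega_j^+$. The pair $\mathbf V_0^\iota$ is the centred version of $\mathbf U^\iota$, and $\mathbf V^\iota_{j+1}$ is the centred version of $\mathcal R\mathbf V^\iota_j$. With $\mathbf W_j=r_j(\mathbf V_j^1-\mathbf V_j^0)$, we have
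\begin{equation}\label{eq:ind}
\mathbb P(\Omega_j^+)\ge1-(j+1)e^{-c/\eps^2},\qquad\tn{\mathbf V_j^0}\le\delta/2,\qquad\tn{\mathbf W_j}\le\delta/2 .
\end{equation}
\end{proposition}
\begin{proof}
We include in the induction the bounds
\begin{equation}\label{eq:ind:m}
\mathfrak m(V_j^0),\ \mathfrak m(W_j)\ \le\ \mathfrak m_*:=\delta^2\Lambda^{-8}.
\end{equation}
For $j=0$, all claims follow from Lemma \ref{lem:first} if $\lambda$, and then $s_0$, are small enough. We can also arrange that $\mathfrak m(V_0^0)\le\mathfrak m_*/2$. Suppose now that the claims hold up to $j$.

\emph{The next events.} Let $\Omega_{j+1}\subset\Omega_j$ be the event on which both $V_j^0$ and $W_j$ satisfy \eqref{eq:small} with threshold $\delta\Lambda^{-3}/4$. Let $\Omega_{j+1}^+\subset\Omega_{j+1}\cap\Omega_j^+$ be the event on which, in addition, $V_j^{0,+}(0)$ and $W_j^+(0)$ are bounded by $\delta\Lambda^{-3}/2$. These events have the required invariance.

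All quantities involved are $C\delta$-regular. Their conditional means are at most $C\delta\Lambda^{-4}$, by centring, reflection and \eqref{eq:ind:m}. It suffices to control them at $C_\Lambda T^4$ points, with thresholds reduced by a constant factor. Here we use periodicity, the Lipschitz bounds in $z$, and a covering by unit balls for $\mathsf q$. For the two forces that start at time zero, the condition at $t\ge C_\Lambda$ follows from the stationary one and \eqref{eq:ind}. By Lemma \ref{lem:conc}, we remove a set of probability at most
\[
C_\Lambda T^4e^{-c_\Lambda/\eps^2}=C_\Lambda\exp\big((4s\lambda^{-4}-c_\Lambda)/\eps^2\big).
\]
For small $s_0$ this proves the first bound in \eqref{eq:ind}.

\emph{The norms.} On the new events, Proposition \ref{prop:contract} applies to $\mathbf V_j^0+\theta\mathbf W_j$ for all complex $|\theta|\le1$. Its image under $\mathcal R$ is holomorphic in $\theta$, and $\theta=1/r_j$ corresponds to $\mathbf V_j^1$. The Schwarz lemma gives
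\[
\tn{\mathcal R\mathbf V_j^0}\le\delta\Lambda^{-1/2},\qquad r_{j+1}\tn{\mathcal R\mathbf V_j^1-\mathcal R\mathbf V_j^0}\le4\delta\Lambda^{-1/2}.
\]
For large $\Lambda$, both remain below $\delta/2$ after centring.

\emph{The marginal coefficients.} Apply Proposition \ref{prop:drift} on $\Omega_j$ to $V_j^0+\theta W_j$. The differences in \eqref{eq:drift} and \eqref{eq:drift:q} are holomorphic in $\theta$. Write $\tau=r_{j+1}/r_j\in[1,2]$ and $W'=r_{j+1}(\mathcal RV_j^1-\mathcal RV_j^0)$. The Schwarz lemma gives
\[
|\E'\mathsf b(W')-\tau\E'\mathsf b(W_j)|+|\E'\mathsf c(W')-\tau\E'\mathsf c(W_j)|\le C_\Lambda\eps^2 .
\]
With $\mathsf q'=\mathsf q(W')\circ S^{-1}$ and $\mathsf q=\mathsf q(W_j)$, it also gives
\[
\big|\E'\av[\eta_1(\mathsf q'-\tau\mathsf q)]\big|\le C_\Lambda\eps^2 .
\]
By Lemma \ref{lem:fixed} and the Schwarz lemma, the field $\eta_1=\overline{\mathsf q'+\tau\mathsf q}$ is $C\delta$-regular, so it is an admissible choice. Taking real parts, we find
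\[
\big|\E'\av|\mathsf q'|^2-\tau^2\,\E'\av|\mathsf q|^2\big|\le C_\Lambda\eps^2 .
\]
The same estimates hold for $V_j^0$, with $\tau=1$. Conditioning on $\Omega_{j+1}$ instead of $\Omega_j$ causes an exponentially small error. Thus
\[
\mathfrak m(V_{j+1}^0)\le\mathfrak m(V_j^0)+C_\Lambda\eps^2,\qquad
\mathfrak m(W_{j+1})\le(r_{j+1}/r_j)^2\,\mathfrak m(W_j)+C_\Lambda\eps^2 .
\]
Iterating, and using $\mathfrak m(W_0)\le C\eps$ and $r_j^2\le\eps^{-1/2}$, we obtain
\[
\mathfrak m(V_{j+1}^0)\le\mathfrak m_*/2+C_\Lambda J\eps^2,\qquad\mathfrak m(W_{j+1})\le C_\Lambda\big(\eps^{1/2}+J\eps^2\big).
\]
Both are at most $\mathfrak m_*$ if $s_0$ and $\sigma$ are small.
\end{proof}

\subsection{Reconstruction}
We now work on $\Omega_\sigma=\Omega_J^+$, and $\E'$ denotes conditioning on this event. Constants $K$ are independent of $\sigma$ and of the scale. For $\eta\in L^2(\mathbb M)$ with $\|\eta\|_2<1$, let $\eta_j=\Lambda^{2j}\eta\circ S^j$.

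Fix $\iota$. Put $\Gamma^{(j)}=\Gamma$ for $j<J$ and $\Gamma^{(J)}=\mathbf 1_{t<1}G$. Starting from $p_{J+1}=0$, we solve
\begin{equation}\label{eq:down}
F_j=V_j^{\iota,+}(p_j,\eta_j),\qquad p_j=\hat p_{j+1}+\nabla\Gamma^{(j)}*F_j,\qquad j=J,\dots,0 .
\end{equation}
Lemma \ref{lem:fixed} applies at each stage and gives $\|p_j\|\le1/2$. For $j=J$ its proof is unchanged, since $e^{\mu|z|}\nabla\Gamma^{(J)}$ is integrable. Finally, let $P$ solve \eqref{eq:first} for $\mathcal G^{\iota,+}$ with $p=p_0$. Define
\[
\psi^\iota_{-1}=\Gamma_1*\mathcal G^{\iota,+}(P),\qquad\psi_j^\iota=(\Gamma^{(j)}*F_j)\circ S^{-j},\quad0\le j\le J.
\]
These fields are bounded by $K$, holomorphic in $\eta$, consistent, and covariant under spatial translations.

\begin{lemma}\label{lem:reconstruct}
For $\eta=0$ there are deterministic functions $m^\iota(t)$ such that
\[
h^\iota=m^\iota+\lambda\sum_{j=-1}^J\psi_j^\iota
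\]
solves \eqref{eq:h} up to time $T$ if $\iota=1$, and equals $h_{\rm KPZ}$ on $[0,T]$ if $\iota=0$.
\end{lemma}
\begin{proof}
The sum $\sum_j\psi_j^\iota$ is real, vanishes for $t\le0$, and has gradient $P$. Up to deterministic functions of time that vanish for $t\le0$, we have $F_0=k_1*\mathcal G^{\iota,+}(P)$ and $F_{j+1}=\mathcal AF_j$. Also $\mathcal H(\Gamma^{(J)}*F_J)=F_J$ for $t<1$. By \eqref{eq:split}, $\mathcal H\sum_j\psi_j^\iota$ therefore telescopes on $\{t<T\}$ to $\mathcal G^{\iota,+}(P)$ plus a deterministic function of time. We choose $m^\iota$ to cancel this function. Solutions of \eqref{eq:kpz} with bounded gradient are unique, since the difference of two of them solves a linear parabolic equation with bounded drift.
\end{proof}

Let $Y_j$ be the field $(\psi_j^1-\psi_j^0)(T,\cdot)$ at $\eta=0$, minus its conditional mean. These fields are jointly stationary in $y$. We write $\|\cdot\|_*$ for the $L^2(\mathbb P')$-norm at any one point, and $\phi_L=L^{-2}\phi(\cdot/L)$.

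\begin{lemma}\label{lem:scales}
We have $\|Y_{-1}\|_*\le K\eps$ and
\begin{equation}\label{eq:Y1}
\|Y_j\|_*+\Lambda^j\|\nabla Y_j\|_*\le K\eps/r_j,\qquad 0\le j\le J.
\end{equation}
For $\phi\in C_c(\R^2)$, real $0\le i\le J$ and $-1\le j\le J$, we have
\begin{equation}\label{eq:Y2}
\|\phi_{\Lambda^i}*Y_j\|_*\le K_\phi\big(\eps\,2^{j-i}+e^{-c/\eps^2}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $d_j$ be the norm of the difference of the slopes $p_j$ for the two values of $\iota$. By \eqref{eq:ind}, the two fields $F_j$ differ by at most $\delta(d_j+1/r_j)$ in $C_b^6$. So \eqref{eq:down} gives $d_j\le\frac12d_{j+1}+1/r_j$. Since $r_j$ is non-decreasing, $d_j\le2/r_j$. These bounds hold for all $\|\eta\|_2<1$, so the difference of the fields $F_j$ is $K/r_j$-regular. Lemma \ref{lem:conc} now gives \eqref{eq:Y1}. It also gives the bound for $Y_{-1}$.

For \eqref{eq:Y2} we treat each $\iota$ separately. Let a dot denote the derivative in a direction $\dot\eta$, at any point of the unit ball, and put $\nu_j(z)=N_{S^{-j}z}(\dot\eta_j)$. By Lemma \ref{lem:fixed} and \eqref{eq:dil},
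\[
N_{S^{-j}z}(\dot p_j)\le\tfrac12N_{S^{-j-1}z}(\dot p_{j+1})+\nu_j(z).
\]
Together with the Lipschitz bounds in the proof of Lemma \ref{lem:first}, this shows that
\[
|\dot\psi_j^\iota(z)|\le K\sum_{l=\max(j,0)}^J2^{j-l}\nu_l(z).
\]
As in \eqref{eq:cell}, we have
\[
\nu_l\le\|\dot\eta\|_2,\qquad\int_{\mathbb T^2}\nu_l(T,y)^2\,dy\le K\Lambda^{2l}\|\dot\eta\|_2^2 .
\]
By the Cauchy--Schwarz inequality, the derivative of $\phi_{\Lambda^i}*\psi_j^\iota(T,\cdot)$ is hence at most
\[
K_\phi\sum_{l\ge j}2^{j-l}\min(1,\Lambda^{l-i})\,\|\dot\eta\|_2\le K_\phi\,2^{j-i}\|\dot\eta\|_2 .
\]
The second estimate of Lemma \ref{lem:conc} gives \eqref{eq:Y2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
Take $h=h^1$. The probability of $\Omega_\sigma$ is bounded in \eqref{eq:ind}. By Lemma \ref{lem:reconstruct}, we have $Y=\lambda\sum_jY_j$ for a suitable constant $m$.

For the one-point bound, let $\phi\in C_c(\R^2)$ be an even probability density. For $0\le j\le l\le J$ and $L=\Lambda^{(j+l)/2}$, stationarity and Lemma \ref{lem:scales} give
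\[
|\E'Y_jY_l|\le\|\phi_L*Y_j\|_*\|Y_l\|_*+\|Y_j\|_*\|Y_l-\phi_L*Y_l\|_*\le K\eps^2\,2^{-(l-j)/2}r_l^{-1}+Ke^{-c/\eps^2}.
\]
Summing over $j$ and $l$, and using $J\eps^2\le K$, we obtain
\[
\|Y\|_*^2\le K\eps^2+K\eps^2\sum_{l\le J}r_l^{-1}\le K\eps^{1/4}.
\]

For the averaged bound, note that $\sqrt T=\Lambda^i$ with $J-1<i\le J$. For any $\phi\in C_c(\R^2)$, Lemma \ref{lem:scales} gives
\[
\|\phi_{\sqrt T}*Y\|_*\le K_\phi\,\eps\sum_{j=0}^J\min\big(r_j^{-1},2^{j-J}\big)+K_\phi Je^{-c/\eps^2}\le K_\phi\,\eps^{5/4}\log(1/\eps).
\]
Since $\eps$ is a fixed multiple of $\sigma$, both stated estimates follow.

It remains to show that the slope is locally small. The conditional mean of each $F_j$ depends on time only, so $\E'p_0=0$ by \eqref{eq:down}. Since $p_0$ is $K$-regular, $\E'|p_0(z)|^2\le K\eps^2$ for all $z$. As $p_0$ is bounded in $C_b^2$, interpolation shows that its weighted $\mathcal C^{1/2}$-norm at $(T,0)$ tends to zero in probability. The same holds for the Gaussian fields in Lemma \ref{lem:first}. The solution $P$ of \eqref{eq:first} vanishes when these data vanish, and it is Lipschitz in them with respect to $N_{(T,0)}$. Since $\nabla h=\lambda P$, we conclude that $N_{(T,0)}(\nabla h,\sigma\xi)\to0$ in probability.
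\end{proof}

\end{document}
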